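\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fX}{\mathfrak X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ave}{Ave}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\title[Subideals which are all isomorphic]{Algebras of bounded operators whose non-trivial closed subideals are all isomorphic}
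\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable Banach space $Z$ for which $\cL(Z)$ has continuum many non-trivial closed subideals, all of them consist of compact operators, and any two of them are isomorphic as Banach algebras. More generally, every finite-dimensional unital algebra with a prescribed nilpotent ideal occurs as $\cL(Z)/\cA(Z)$ with the ideal $\cK(Z)/\cA(Z)$, where $\cA(Z)$ denotes the approximable operators. We also obtain a reflexive space which fails the approximation property although every compact operator on it is approximable.
\end{abstract}

\maketitle

\section{Introduction}

For a real or complex Banach space $X$, let $\cL(X)$ denote the algebra of bounded operators on $X$, $\cK(X)$ the compact operators, and $\cA(X)$ the approximable operators, that is, the norm limits of finite rank operators. Two different closed ideals of $\cL(X)$ cannot be isomorphic as Banach algebras \cite[Added in Proof]{JS21}. Tylli and Wirzenius \cite{TW23} discovered that this rigidity is lost for subideals. Here a \emph{closed $\cI$-subideal} of $\cL(X)$ is a closed ideal $\cJ$ of a closed ideal $\cI$ of $\cL(X)$, and $\cJ$ is \emph{non-trivial} if it is not an ideal of $\cL(X)$.

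Their main result \cite[Theorem 2.1]{TW23} provides continuum many mutually isomorphic non-trivial closed $\cK(Z_p)$-subideals on certain non-reflexive direct sums $Z_p$ from \cite{TW22}. In \cite[Section 3]{TW25} they added a second family to the same isomorphism class. These results concern particular families and do not describe the remaining subideals. We prove that the phenomenon occurs in its extreme form: \emph{there is a separable space $Z$ such that $\cL(Z)$ has continuum many non-trivial closed subideals, and all of them are contained in $\cK(Z)$ and are mutually isomorphic.} No restriction is placed on the intermediate ideal $\cI$. If one only considers $\cK(Z)$-subideals, the space can be taken reflexive.

To list all the subideals one has to compute $\cK(Z)/\cA(Z)$ for a space without the approximation property (A.P.), and little has been known about this quotient, see \cite{TW21}, \cite{TW22}. It was left open in \cite[Remarks 3.5.(ii)]{TW23} whether it can be non-zero with zero product. Whether it can vanish on a space without the A.P.\ is an old question, see \cite[Problem 1.e.9]{LT77} and \cite[Problem 2.7]{C01}. We answer both questions affirmatively by showing that every finite-dimensional nilpotent algebra occurs. In fact, we determine all pairs $(\cL(Z)/\cA(Z),\cK(Z)/\cA(Z))$ of finite dimension. For the Calkin algebra $\cL(Z)/\cK(Z)$ alone, finite-dimensional algebras were realised by Kania and Laustsen \cite{KL17} in the semisimple complex case, and by Liu and Shen \cite{LS26} in general.

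Section \ref{sub} contains the statements and the application to subideals. The main construction is in Section \ref{con}. It combines the trace on overlapping blocks of Enflo \cite{E73} and Davie \cite{Da73} with random norms that keep operators close to scalars, an idea due to Gluskin \cite{G81}, Szarek \cite{S86} and Mankiewicz \cite{M89}. The new point is that the trace is then the \emph{only} obstruction to approximation by finite rank operators. In Section \ref{ext} we remove the unwanted non-compact operators with the help of the Argyros--Haydon space \cite{AH11}.

We refer to \cite{LT77} for Banach spaces and to \cite{D00} for Banach algebras. The scalar field $\mathbb K$ is $\mathbb R$ or $\mathbb C$, and $\cong$ denotes isomorphism of Banach algebras.

\section{Closed subideals which form a single isomorphism class}\label{sub}

We need two known facts. Every non-zero closed subideal $\cJ$ of $\cL(X)$ satisfies
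\begin{equation}\label{min}
\cA(X)\subset\cJ,
\end{equation}
see \cite[Theorem 2.5.8.(ii)]{D00} or \cite[(2.1)]{TW23}. By a theorem of Chernoff \cite[Corollary 3.2]{Ch73}, an isomorphism between subalgebras of $\cL(X)$ that contain the finite rank operators has the form $S\mapsto USU^{-1}$ for an invertible $U\in\cL(X)$.

The case $m=1$ of the following theorem is the result announced above.

\begin{theorem}\label{main}
Let $m\in\mathbb N$.

(i) There is a separable Banach space $Z$ with $\dim\cK(Z)/\cA(Z)=m+1$ such that the non-trivial closed subideals of $\cL(Z)$ are precisely the linear subspaces
\[
\cA(Z)\varsubsetneq\cJ\varsubsetneq\cK(Z).
\]
They form exactly $m$ isomorphism classes of Banach algebras, each of the size of the continuum.

(ii) There is a separable reflexive space $W$ for which the same statements hold for the non-trivial closed $\cK(W)$-subideals of $\cL(W)$.
\end{theorem}

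We deduce this from two realisation theorems. In both of them $\cB\neq\{0\}$ is a finite-dimensional unital algebra over $\mathbb K$, and $\cR$ is a nilpotent two-sided ideal of $\cB$, possibly zero.

\begin{theorem}\label{thmW}
Let $1<p\le\infty$. There are a closed subspace $W$ of an $\ell^p$-sum of a sequence of finite-dimensional spaces (a $c_0$-sum if $p=\infty$), and an injective unital homomorphism $\pi:\cB\to\cL(W)$, such that $W$ fails the A.P.\ and
\[
\cK(W)=\pi(\cR)\oplus\cA(W).
\]
\end{theorem}

\begin{theorem}\label{thmZ}
There are a separable space $Z$ failing the A.P.\ and a linear map $\widetilde\pi:\cB\to\cL(Z)$ such that $b\mapsto\widetilde\pi(b)+\cA(Z)$ is an algebra isomorphism of $\cB$ onto $\cL(Z)/\cA(Z)$ which carries $\cR$ onto $\cK(Z)/\cA(Z)$. Moreover, $\widetilde\pi(b)$ is invertible whenever $b$ is.
\end{theorem}

They will be applied to the algebra
\begin{equation}\label{triang}
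\cB=\Big\{(a,v,\lambda):=\begin{bmatrix}a&v\\0&\lambda\end{bmatrix}: a\in M_{m+1}(\mathbb K),\ v\in\mathbb K^{m+1},\ \lambda\in\mathbb K\Big\}
\end{equation}
and its ideal $\cR=\{(0,v,0):v\in\mathbb K^{m+1}\}$.

\begin{lemma}\label{alg}
The non-trivial subideals of the algebra \eqref{triang} are the linear subspaces $\{0\}\neq V\varsubsetneq\cR$. Two of them of equal dimension are conjugate by an invertible element of $\cB$.
\end{lemma}

\begin{proof}
Since $\cR^2=\{0\}$, every subspace of $\cR$ is an ideal of $\cR$. Only $\{0\}$ and $\cR$ are stable under left multiplication by $\cB$. Conjugation by $(a,0,1)$ acts on $\cR$ as $v\mapsto av$, which gives the last assertion.

Now let $\cJ$ be an $\cI$-subideal containing some $x=(a,v,\lambda)\notin\cR$. If $\lambda\ne0$, then $\cR=\cR x\subset\cI$, and hence $\cR=\cR x\subset\cJ$. If $a\neq0$, then $\cI$ contains the corner $M=M_{m+1}(\mathbb K)$ and $M\cR=\cR$, so $\cJ$ contains the span of $Mx\cR$, which is $\cR$. Thus $\cJ/\cR$ is a subideal of $M_{m+1}(\mathbb K)\oplus\mathbb K$. Every ideal of the latter algebra is unital, so $\cJ/\cR$ is an ideal, and so is $\cJ$.
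\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Take $Z$ from Theorem \ref{thmZ} for the algebra \eqref{triang}. By \eqref{min} and Lemma \ref{alg}, the non-trivial closed subideals of $\cL(Z)$ are the spaces
\[
\cJ_V=\widetilde\pi(V)+\cA(Z),\qquad \{0\}\ne V\varsubsetneq\cR.
\]
If $V'=bVb^{-1}$, then $\cJ_{V'}=\widetilde\pi(b)\cJ_V\widetilde\pi(b)^{-1}$. Conversely, by Chernoff's theorem an isomorphism $\cJ_V\to\cJ_{V'}$ maps $\cA(Z)$ onto itself. Hence $\cJ_V\cong\cJ_{V'}$ if and only if $\dim V=\dim V'$. For each of the dimensions $1,\dots,m$ there are continuum many $V$.

(ii) Take $W$ from Theorem \ref{thmW} with $p=2$. By \eqref{min} the non-zero closed ideals of $\cK(W)$ are the spaces $\pi(V)+\cA(W)$, where $V$ is a subspace of $\cR$. If $\{0\}\neq V\neq\cR$, this space is not stable under left multiplication by $\pi(\cB)$. The isomorphism classes are found as in (i).
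\end{proof}

\begin{remarks}
(i) Theorem \ref{main} is optimal in two further respects. If $X$ is separable, then $\cL(X)$ has at most continuum many elements, so by Chernoff's theorem no isomorphism class of closed subideals is larger than the continuum. By \eqref{min}, non-trivial closed $\cK(X)$-subideals can only exist if $\dim\cK(X)/\cA(X)\ge2$.

(ii) Take $\cB=\mathbb K$ and $\cR=\{0\}$. Theorem \ref{thmW} gives a separable reflexive space $W$ failing the A.P.\ with $\cK(W)=\cA(W)$, which settles \cite[Problem 1.e.9]{LT77}. Theorem \ref{thmZ} gives a space $Z$ failing the A.P.\ with $\cL(Z)=\mathbb KI_Z\oplus\cA(Z)$.

(iii) The ideal $\cK(X)/\cA(X)$ always lies in the radical of $\cL(X)/\cA(X)$, because $I_X+S$ is Fredholm for compact $S$. It is therefore nilpotent if it has finite dimension, so the hypothesis on $\cR$ is necessary. Taking for $\cB$ the unitisation of $\cR$, we see that \emph{a finite-dimensional algebra has the form $\cK(X)/\cA(X)$ if and only if it is nilpotent}, and then $X$ can be chosen reflexive.
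\end{remarks}

\section{Finite-dimensional compact-by-approximable algebras}\label{con}

In this section we prove Theorem \ref{thmW}. We first encode $\cB$ by invariant subspaces, using a standard device (cf.\ Brenner \cite{B67}).

\begin{lemma}\label{inv}
Let $F_0$ be a faithful finite-dimensional unital left module over an algebra $\cC$, and let $F=F_0^r$, where $r=\dim F_0$. There are finitely many submodules of $F$ such that the linear maps leaving all of them invariant are exactly the maps $f\mapsto cf$ with $c\in\cC$.
\end{lemma}

\begin{proof}
Take the $r$ coordinate subspaces, the diagonal, and $\cC\xi$, where the entries of $\xi\in F$ form a basis of $F_0$. A map preserving the coordinate subspaces and the diagonal has the form $a\oplus\dots\oplus a$. If it sends $\xi$ to $c\xi$, then $a=c$.
\end{proof}

Apply this to $F_0=\cB$. We obtain a module $E$ and subspaces $E_0,\dots,E_s$ with
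\begin{equation}\label{stab}
\cB=\{a\in\cL(E):aE_k\subset E_k\text{ for }0\le k\le s\},
\end{equation}
where we include $E_0=\{0\}$ and $E_1=E$ in the list. Give $E$ a Euclidean norm $|\cdot|$. Choose $\ell\geq1$ with $\cR^\ell=\{0\}$, and let $D$ act as $2^{-j/\ell}$ on $\cR^jE\ominus\cR^{j+1}E$ for $0\le j<\ell$, where $\cR^0E=E$. Put $|e|_n=|D^ne|$, and let $\|a\|_n=\|D^naD^{-n}\|$ be the corresponding operator norm. Then
\begin{equation}\label{weights}
|e|_{n+1}\le|e|_n\le2|e|_{n+1},\qquad \|a\|_n\le2^{|m-n|}\|a\|_m\qquad(m,n\ge0).
\end{equation}
Each $b\in\cB$ is block triangular for the filtration $(\cR^jE)$. Conjugation by $D^n$ fixes its diagonal blocks and sends the other blocks to $0$ as $n\to\infty$. The diagonal blocks vanish for $b\in\cR$, whereas any $b\notin\cR$ acts non-trivially on $E/\cR E$. Hence, for $b\in\cB$,
\begin{equation}\label{rad}
\sup_n\|b\|_n<\infty,\qquad\text{and}\qquad \|b\|_n\to0\iff b\in\cR.
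\end{equation}

Put
\[
d_n=2^{4^n},\quad N_n=d_n^{20},\quad \mu_n=d_n^{-1/3},\quad \kappa_n=8^{-n}d_n,\quad L_n=4^n,\quad M_n=64^n,
\]
so that $d_{n+1}=d_n^4$. Let $H_n=\mathbb R^{d_n}$ be mutually orthogonal Euclidean spaces, with identity matrices $I_n$. For $1\le i\le N_n$ and $0\le k\le s$ choose independent, uniformly distributed unit vectors
\[
g^k_{n,i}\in H_n,\qquad u_{n,i}\in H_n,\qquad v_{n,i}\in H_{n+1}.
\]
Almost surely they are all distinct. Let $G_n$ be the set of chosen vectors lying in $H_n$, so that $|G_n|\le(s+3)N_n$. We write $\Ave_i$ for the average over $i\le N_n$.

\begin{lemma}\label{random}
Almost surely there is $n_0$ such that the following hold for all $n\ge n_0$.
\begin{enumerate}
\item[(P1)] $|\langle g,g'\rangle|\le\mu_n$ for distinct $g,g'\in G_n$.
\item[(P2)] $\sum_{i\in J}\langle h,u_{n,i}\rangle^2\le36|h|^2$ whenever $h\in H_n$ and $|J|\le\kappa_n$.
\item[(P3)] If $m\le n+2$ and $A:H_n\to H_m$ is linear, with $\tr A=0$ in case $m=n$, then
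\[
\Ave_i\max_{g\in G_m}|\langle Ag^0_{n,i},g\rangle|\le2\mu_n\|A\|.
\]
\item[(P4)] The absolute values of the entries of each of the matrices
\[
\Ave_i g^k_{n,i}(g^k_{n,i})^{\mathsf T}-\frac{I_n}{d_n},\qquad
\Ave_i(u_{n,i}+v_{n,i})(u_{n,i}-v_{n,i})^{\mathsf T}-\frac{I_n}{d_n}+\frac{I_{n+1}}{d_{n+1}}
\]
have sum at most $\mu_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Borel--Cantelli lemma it suffices to show that the probabilities of failure are summable. L\'evy's inequality \cite{MS86} says that a $2$-Lipschitz function $\phi$ of mean zero on the sphere of $H_n$ satisfies
\begin{equation}\label{levy}
\mathbb P(|\phi|>\mu_n/2)\le C\exp(-cd_n^{1/3}),
\end{equation}
with absolute constants $C,c>0$. A union bound gives (P1).

For (P2), write $u_{n,i}=\gamma_i/|\gamma_i|$ with standard Gaussian vectors $\gamma_i$. Outside a set of probability $N_ne^{-cd_n}$ all of them have length at least $\sqrt{d_n}/2$. For fixed $J$ with $|J|\le d_n$, the matrix $(\gamma_i)_{i\in J}$ has norm greater than $3\sqrt{d_n}$ with probability at most $e^{-d_n/2}$, see \cite[Theorem II.13]{DS01}. There are only $\exp(O(2^{-n}d_n))$ sets with $|J|\le\kappa_n$.

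Each matrix in (P4) has order at most $2d_{n+1}$. It is an average of $N_n$ independent centred matrices whose Hilbert--Schmidt norms have second moment at most $4$. The sum in question thus has expectation at most $4d_{n+1}N_n^{-1/2}=4d_n^{-6}$, and Markov's inequality applies.

For (P3), write $g_i=g^0_{n,i}$ and $t=d_n^{19}$. For each $m\le n+2$ fix a $\mu_n/2$-net in the set of admissible $A$ with $\|A\|\le1$. For large $n$ its size can be taken at most $(6/\mu_n)^{d_nd_m}\le\exp(d_n^{18})$. Given $A$ in the net, call $g\in G_m$ a \emph{witness} for $i$ if $|\langle Ag_i,g\rangle|>\mu_n/2$. For a set $I$ of $t$ indices consider the event
\begin{equation}\label{event}
\text{each $i\in I$ has a witness outside }\{g_j:j\in I,\ j\ne i\}.
\end{equation}
Condition on all vectors except the $g_i$ with $i\in I$. The $t$ requirements in \eqref{event} then become independent. By \eqref{levy} each has probability at most $C|G_m|\exp(-cd_n^{1/3})\le(eN_n)^{-1}$ for large $n$. This includes the possible witness $g_i$ when $m=n$, since $\langle Ag_i,g_i\rangle$ has mean $\tr A/d_n=0$. Hence the probability that \eqref{event} occurs for some $m$, $A$ and $I$ is at most $(n+2)\exp(d_n^{18}-d_n^{19})$.

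Suppose that none of these events occurs. Then for each $A$ in the net fewer than $4t$ indices have a witness. Otherwise, fix one witness for each of $4t$ indices and select each of these indices independently with probability $1/2$. Discard a selected $i$ if its witness is $g_j$ for a selected $j\ne i$. Each index survives with probability at least $1/4$, so some outcome contains a set $I$ as in \eqref{event}. Consequently the average in (P3) is at most $\mu_n/2+4/d_n$ on the net, and at most $\mu_n+4/d_n\le2\mu_n$ whenever $\|A\|\le1$.
\end{proof}

Fix such vectors. From now on all \emph{levels} $n,m$ are at least $n_0$. Consider sequences $x=(x_n)_{n\ge n_0}$ of real-linear maps $x_n:H_n\to E$, and regard $x$ as a map on the algebraic direct sum of the $H_n$. Let $|x_n|$ be the Hilbert--Schmidt norm, $|x_n|_n=|D^nx_n|$ and $|x|^2=\sum_n|x_n|^2$. We write $h\otimes e$ for the map $h'\mapsto\langle h',h\rangle e$. Define
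\[
\nu_n(x)=\max\Big\{|x_n|_n,\ \ M_n\max_{k,i}\dist_n\big(x(g^k_{n,i}),E_k\big),\ \ L_n\max_i|x(u_{n,i}+v_{n,i})|_n\Big\},
\]
where $\dist_n$ refers to $|\cdot|_n$. Let $W$ be the space of all $x$ such that $(\nu_n(x))$ belongs to $\ell^p$ (to $c_0$ if $p=\infty$), and let $\|x\|$ be the norm of this sequence.

The seminorm $\nu_n$ depends only on $x_n$ and $x_{n+1}$, and it controls $x_n$. So $W$ is a closed subspace of an $\ell^p$-sum, or $c_0$-sum, of finite-dimensional spaces. Let $P_n$ denote truncation to the levels at most $n$. By the Hahn--Banach theorem,
\begin{equation}\label{dense}
\textstyle\bigcup_nP_n^*W^*\text{ is norm dense in }W^*.
\end{equation}
For $b\in\cB$ put $\pi(b)x=(bx_n)$. By \eqref{stab} we have $\nu_n(\pi(b)x)\le\|b\|_n\nu_n(x)$. By \eqref{rad}, $\pi$ is an injective unital homomorphism into $\cL(W)$, and $\pi(\cR)\subset\cK(W)$.

Below, $C$ denotes a constant, and $\eps_n$ denotes a positive sequence with $K^n\eps_n\to0$ for every $K$, such as $C^n\mu_n$. Both may change from line to line, and they depend only on the data fixed so far. The definition of the norm gives
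\begin{gather}
|P_mx|\le2^{m+1}\|x\|,\qquad \|P_mx\|\le4M_m|P_mx|,\label{crude}\\
\|h\otimes e\|\le C|e|_m\Big(|h|+M_m\max_{g\in G_m}|\langle h,g\rangle|\Big)\qquad(h\in H_m).\label{flat}
\end{gather}
We also have
\begin{equation}\label{test}
\|(u_{n,i}-v_{n,i})\otimes e\|\le C|e|_n\quad(e\in E),\qquad
\|g^k_{n,i}\otimes e\|\le C|e|_n\quad(e\in E_k).
\end{equation}
Indeed, only $\nu_{n-1}$, $\nu_n$ and $\nu_{n+1}$ can be non-zero on these vectors. By (P1) all terms carrying a weight $L$ or $M$ are at most $\eps_n|e|_n$, with one possible exception in each case. The exceptional terms vanish, because $\langle u_{n,i}-v_{n,i},u_{n,i}+v_{n,i}\rangle=0$ and $\dist_n(e,E_k)=0$, respectively.

For $T\in\cL(W)$ define $T(h,h')\in\cL(E)$ and the normalised traces by
\[
T(h,h')e=\big(T(h'\otimes e)\big)(h),\qquad \beta_n(T)=\frac1{d_n}\sum_{j=1}^{d_n}T(h_j,h_j),
\]
where $(h_j)$ is the standard basis of $H_n$. By \eqref{crude}, $\|T(h,h')\|\le C^n\|T\||h||h'|$ if $h$ and $h'$ lie in the levels at most $n+2$.

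\begin{lemma}\label{trace}
The limit $\beta(T)=\lim_n\beta_n(T)$ exists for every $T\in\cL(W)$, and
\begin{equation}\label{rate}
\|\beta_n(T)-\beta(T)\|_n\le CL_n^{-1}\|T\|.
\end{equation}
The map $\beta$ is a bounded linear map into $\cB$ such that $\beta(\pi(b))=b$ for $b\in\cB$, $\beta(\cA(W))=\{0\}$ and $\beta(\cK(W))\subset\cR$. The space $W$ fails the A.P.
\end{lemma}

\begin{proof}
Let $\|T\|\le1$. By \eqref{test} and the third term of $\nu_n$,
\[
\|T(u_{n,i}+v_{n,i},u_{n,i}-v_{n,i})\|_n\le CL_n^{-1}.
\]
Averaging and (P4) give $\|\beta_n(T)-\beta_{n+1}(T)\|_n\le CL_n^{-1}$. Convergence and \eqref{rate} now follow from \eqref{weights}, since $\sum_{m\ge n}2^{m-n}L_m^{-1}=2L_n^{-1}$. Clearly $\beta_n(\pi(b))=b$. If $T=TP_l$, then $\beta_n(T)=0$ for $n>l$, so $\beta$ vanishes on $\cA(W)$ by \eqref{dense}.

For a unit vector $e\in E_k$, \eqref{test} and the second term of $\nu_n$ give
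\[
\dist\big(T(g^k_{n,i},g^k_{n,i})e,E_k\big)\le C2^nM_n^{-1}.
\]
Average over $i$, use (P4) and let $n\to\infty$. This shows that $\beta(T)e\in E_k$, whence $\beta(T)\in\cB$ by \eqref{stab}.

If $T$ is compact, then $\sup_{\|x\|\le1}\nu_n(Tx)\to0$. Since $E_1=E$, \eqref{test} yields $\max_i\|T(g^1_{n,i},g^1_{n,i})\|_n\to0$. By (P4) and \eqref{rate} we get $\|\beta(T)\|_n\to0$, so $\beta(T)\in\cR$ by \eqref{rad}.

Finally, the averaging in the first paragraph writes each matrix entry of $\beta_n-\beta_{n+1}$, including the error from (P4), as a finite sum $T\mapsto\sum_jf_j(Tx^{(j)})$ with $f_j\in W^*$, $x^{(j)}\in W$ and $\sum_j\|f_j\|\|x^{(j)}\|\le C2^{-n}$. Hence a diagonal entry of $\beta$ is an infinite sum of this form with $\sum_j\|f_j\|\|x^{(j)}\|<\infty$. It vanishes on the finite rank operators and equals $1$ at the identity. So $W$ fails the A.P.\ by Grothendieck's criterion \cite[Theorem 1.e.4]{LT77}.
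\end{proof}

The next lemma says that at level $n$ an operator behaves like $\beta_n(T)$, apart from a small set of directions.

\begin{lemma}\label{rigid}
Let $\|T\|\le1$. For all large $n$ there is a set $J\subset\{1,\dots,N_n\}$ with $|J|\le\kappa_n$ such that
\[
|(Tx)(u_{n,i})-\beta_n(T)x(u_{n,i})|\le8^{-n}|x|\qquad(i\notin J,\ x\in P_{n+2}W).
\]
\end{lemma}

\begin{proof}
Consider $\Theta x=(Tx)_n-\beta_n(T)x_n$, for $x\in P_{n+2}W$, as a map between real Euclidean spaces. We estimate its Hilbert--Schmidt norm block by block. Fix $m\le n+2$ and vectors $e,e'$ from a real orthonormal basis of $E$. Define $S:H_n\to H_m$ by
\[
\langle Sh,h'\rangle=\operatorname{Re}\langle T(h,h')e,e'\rangle.
\]
The corresponding block of $\Theta$ is the transpose of $A$, where $A=S$ if $m\neq n$, and $A=S-(\tr S/d_n)I_n$ if $m=n$. In both cases $\|A\|,\|S\|\le C^n$ and $\tr(A^{\mathsf T}S)=\|A\|_{HS}^2$.

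Write $g_i=g^0_{n,i}$. Since $E_0=\{0\}$, every $y\in W$ satisfies $|y(g_i)|\le2^nM_n^{-1}\|y\|=32^{-n}\|y\|$. Take $y=T(Ag_i\otimes e)$ and use \eqref{flat} to get
\[
\langle Sg_i,Ag_i\rangle\le32^{-n}\|Ag_i\otimes e\|\le C\,32^{-n}\Big(|Ag_i|+M_m\max_{g\in G_m}|\langle Ag_i,g\rangle|\Big).
\]
Put $\alpha=\|A\|_{HS}/\sqrt{d_n}$. By (P4), the average of the left side is at least $\alpha^2-\eps_n$, and $\Ave_i|Ag_i|\le\alpha+\eps_n$. By (P3), the last term contributes at most $\eps_n$ to the average. Thus $\alpha^2\le C\,32^{-n}\alpha+\eps_n$, and so $\alpha\le C\,32^{-n}$. Summing over the blocks gives
\[
\|\Theta\|_{HS}^2\le Cn\,2^{-10n}d_n.
\]

Let $\theta_i(x)=(\Theta x)(u_{n,i})$, and let $J$ consist of those $i$ for which the Euclidean operator norm of $\theta_i$ exceeds $8^{-n}$. If $J$ had a subset $J'$ of size $\kappa_n$, then (P2) would give
\[
2^{-9n}d_n=64^{-n}\kappa_n\le\sum_{i\in J'}\|\theta_i\|_{HS}^2\le36\|\Theta\|_{HS}^2\le Cn\,2^{-10n}d_n.
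\]
This is false for large $n$.
\end{proof}

The truncations $P_n$ are not uniformly bounded, because they separate $u_{n,i}$ from $v_{n,i}$. On a small set $J$ of indices this can be repaired at the next level, which has much larger dimension. Put
\[
Q_{n,J}x=P_nx-\sum_{i\in J}v_{n,i}\otimes x(u_{n,i}).
\]
Note that $Q_{n,J}P_n=Q_{n,J}$ and $P_nQ_{n,J}=P_n$. By (P1), the Gram matrix of any $d_n$ or fewer of the vectors $v_{n,i}$ has norm at most $1+d_n\mu_{n+1}\le2$. Therefore
\begin{equation}\label{bessel}
\Big|\sum_{i\in J}v_{n,i}\otimes e_i\Big|^2\le2\sum_{i\in J}|e_i|^2\qquad(|J|\le d_n,\ e_i\in E).
\end{equation}

\begin{lemma}\label{cut}
If $|J|\le\kappa_n$, then for all $x\in W$
\[
\|Q_{n,J}x\|\le C\|x\|+L_n\max_{i\notin J}|x(u_{n,i})|_n.
\]
\end{lemma}

\begin{proof}
Let $e_i=x(u_{n,i})$, $w=\sum_{i\in J}v_{n,i}\otimes e_i$ and $y=Q_{n,J}x$. By (P2), $\sum_{i\in J}|e_i|_n^2\le36\|x\|^2$. So $|D^nw|\le C\|x\|$ by \eqref{bessel}, and
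\[
\mu_{n+1}\sum_{i\in J}|e_i|_n\le6\mu_{n+1}\sqrt{d_n}\,\|x\|\le\eps_n\|x\|.
\]
By (P1) it follows that $|w(v_{n,i})-e_i|_n\le\eps_n\|x\|$ for $i\in J$, and that $|w(g)|_n\le\eps_n\|x\|$ for all other $g\in G_{n+1}$. Hence $\nu_{n+1}(y)\le C\|x\|$ and
\[
\nu_n(y)\le C\|x\|+L_n\max_{i\notin J}|e_i|_n.
\]
Finally, $\nu_l(y)=\nu_l(x)$ for $l<n$, and $\nu_l(y)=0$ for $l>n+1$.
\end{proof}

\begin{prop}\label{approx}
If $T\in\cL(W)$ and $\beta(T)=0$, then there is a bounded sequence $(R_n)$ of finite rank operators on $W$ such that $\|R_n^*f-T^*f\|\to0$ for every $f\in W^*$.
\end{prop}

\begin{proof}
Assume that $\|T\|\le1$, let $n$ be large, and put $m=n+1$. We cut the range of $T$ at level $n$ and its domain at level $m$.

Take $J$ from Lemma \ref{rigid}. For $x\in P_{n+2}W$ and $i\notin J$, \eqref{rate} and \eqref{crude} give
\[
|(Tx)(u_{n,i})|_n\le\|\beta_n(T)\|_n|x_n|_n+8^{-n}2^{n+3}\|x\|\le CL_n^{-1}\|x\|.
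\]
By Lemma \ref{cut},
\begin{equation}\label{range}
\|Q_{n,J}Tx\|\le C\|x\|\qquad(x\in P_{n+2}W).
\end{equation}

Next let
\[
J_0=\{i\le N_m:|P_nT(v_{m,i}\otimes e)|>d_n^{-1}|e|\text{ for some }e\in E\}.
\]
In the Euclidean norms, the restriction of $P_nT$ to level $m+1$ has norm at most $C^n$ and rank at most $Cd_n$. Its squared Hilbert--Schmidt norm is thus at most $C^nd_n$. By \eqref{bessel}, any $J'\subset J_0$ with $|J'|\le\kappa_m$ satisfies $|J'|d_n^{-2}\le C^nd_n$. Since $\kappa_m=8^{-m}d_n^4$, we conclude that $|J_0|\le\kappa_m/2$ for large $n$. Define
\[
R_n=Q_{n,J}\,T\,Q_{m,J_0}.
\]

Let $\|x\|\le1$ and $J_x=\{i\le N_m:|x(u_{m,i})|_m>L_m^{-1}\}$. By (P2), $|J_x|\le36L_m^2\le\kappa_m/2$ for large $n$. Write $Q_{m,J_0}x=x'+x''$, where
\[
x'=Q_{m,J_0\cup J_x}x,\qquad x''=\sum_{i\in J_x\setminus J_0}v_{m,i}\otimes x(u_{m,i}).
\]
Then $x'\in P_{n+2}W$, $P_mx'=P_mx$, and $\|x'\|\le C$ by Lemma \ref{cut}. By the definition of $J_0$,
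\begin{equation}\label{small}
|P_nTx''|\le36L_m^2\,d_n^{-1}\,2^m\le\eps_n.
\end{equation}
Since $\|Q_{n,J}y\|\le C^n|P_ny|$ for all $y\in W$, \eqref{range} and \eqref{small} show that $\|R_nx\|\le C$.

It remains to prove convergence. By \eqref{dense} we may assume that $f=f\circ P_l$ for some $l$. For $n\ge l$ and $x$ as above,
\[
f(R_nx)-f(Tx)=(T^*f)(x'-x)+f(P_nTx'').
\]
The last term has modulus at most $\eps_n\|f\|$ by \eqref{small} and \eqref{crude}. The vector $x'-x$ lies in $\ker P_m$ and has norm at most $C$. By \eqref{dense}, the norm of the restriction of $T^*f$ to $\ker P_m$ tends to $0$. Both estimates are uniform for $\|x\|\le1$.
\end{proof}

We can now assemble the pieces. The final convexity argument goes back to Kalton \cite{K74} and John \cite{J90}.

\begin{proof}[Proof of Theorem \ref{thmW}]
Let $S\in\cK(W)$. By Lemma \ref{trace}, $r=\beta(S)$ belongs to $\cR$, and $T=S-\pi(r)$ is a compact operator with $\beta(T)=0$. The operators of Proposition \ref{approx} satisfy $x^{**}(R_n^*f)\to x^{**}(T^*f)$ for all $f\in W^*$ and $x^{**}\in W^{**}$. For a bounded sequence of compact operators with a compact limit, this is equivalent to weak convergence in $\cK(W)$ \cite[Corollary 3]{K74}. By Mazur's theorem $T\in\cA(W)$. Thus $\cK(W)=\pi(\cR)+\cA(W)$. The sum is direct, since $\beta$ vanishes on $\cA(W)$ and $\beta(\pi(r))=r$. The failure of the A.P.\ was shown in Lemma \ref{trace}.
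\end{proof}

\section{Finite-dimensional quotients $\cL(Z)/\cA(Z)$}\label{ext}

The space of Theorem \ref{thmZ} will be an extension of a subspace of $c_0$ by a space with very few operators. We need the following variant of a theorem of Kania and Laustsen \cite[Theorem 1.2]{KL17}, in which the quotient is $c_0$. Related subspaces of the Argyros--Haydon space are studied in \cite[Section 2]{AM19}.

\begin{prop}\label{AH}
There are a separable space $\fX$ containing no copy of $c_0$, and a bounded linear surjection $q:\fX\to c_0$, whose kernel $Y$ has a basis and the following properties.
\begin{enumerate}
\item[(a)] $Y^*$ is isomorphic to $\ell^1$, and the restriction map $\fX^*\to Y^*$ has a bounded linear right inverse.
\item[(b)] Every compact operator $S:U\to c_0$, where $U$ is any Banach space, has a compact lifting $\widetilde S:U\to\fX$ with $q\widetilde S=S$ and $\|\widetilde S\|\le C\|S\|$.
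\item[(c)] Every bounded operator $Y\to\fX$ is a scalar multiple of the inclusion plus a compact operator.
\end{enumerate}
\end{prop}

\begin{proof}
The complex case follows by complexification, so let $\mathbb K=\mathbb R$. In this proof we use the notation of \cite{AH11}. Let $\fX\subset\ell^\infty(\Gamma)$ be the hereditarily indecomposable space $\fX_{\mathrm K}$ constructed there. The set $\Gamma$ is a disjoint union of finite sets $\Delta_n$, and $\Gamma_n=\bigcup_{j\le n}\Delta_j$. The space has a basis $(d_\gamma)$ with biorthogonal functionals $d_\gamma^*=e_\gamma^*-c_\gamma^*$, where $e_\gamma^*$ is evaluation at $\gamma$. The decomposition into the spaces $[d_\gamma:\gamma\in\Delta_n]$ is shrinking, and $\fX^*=\ell^1(\Gamma)$ with an equivalent norm. Block sequences and ranges refer to this decomposition. Restriction to $\Gamma_n$ has an inverse $i_n:\ell^\infty(\Gamma_n)\to[d_\gamma:\gamma\in\Gamma_n]$ of norm at most $2$.

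By the definition of $\Gamma$ in \cite[Section 4]{AH11}, the set $\Delta_{n+1}$ contains $\gamma_n=(n+1,m_2^{-1},0)$, for which $c^*_{\gamma_n}=0$. Put $\Lambda=\{\gamma_n:n\geq1\}$ and
\[
qx=(x(\gamma_n))_n=(d^*_{\gamma_n}(x))_n\in c_0.
\]
Then $Y=\ker q=[d_\gamma:\gamma\notin\Lambda]$, and
\begin{equation}\label{vanish}
i_nu=u\ \text{ on }\Lambda\cap\Gamma_n,\qquad i_nu=0\ \text{ on }\Lambda\setminus\Gamma_n.
\end{equation}
So the span of the first $n$ unit vectors of $c_0$ has a linear lifting of norm at most $2$. A compact operator $S$ into $c_0$ is a sum $\sum_lS_l$ of operators with ranges in such spans, where $\sum_l\|S_l\|\le2\|S\|$. This proves (b) and the surjectivity of $q$. It also follows that $Y^\perp=\ell^1(\Lambda)$, which gives (a).

For (c) we follow the proof of \cite[Theorem 7.4]{AH11}, as is done in \cite[Section 2]{KL17}. Each $\gamma$ has a weight $m_j^{-1}$. A block sequence $(x_k)$ is a \emph{RIS} if, for some $C$ and some increasing sequence $(j_k)$, we have $\|x_k\|\le C$, $j_{k+1}>\max\ran x_k$, and $|x_k(\gamma)|\le Cm_j^{-1}$ whenever $\gamma$ has weight $m_j^{-1}$ with $j<j_k$. We use two facts.
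\begin{enumerate}
\item[(A1)] A bounded block sequence $x_k=i_{n_k}u_k$ is a RIS if all the $u_k$ are supported on weights at least $m_N^{-1}$ for a fixed $N$. It is also a RIS if each $u_{k+1}$ is supported on weights less than $m_{n_k}^{-1}$. See \cite[Section 5]{AH11}.
\item[(A2)] If $T:Y\to\fX$ is bounded and $(x_k)$ is a RIS in $Y$, then $\dist(Tx_k,\mathbb Rx_k)\to0$.
\end{enumerate}
Fact (A2) is \cite[Proposition 7.3]{AH11}, which is stated there for operators defined on all of $\fX$. Its proof, including \cite[Lemma 7.2]{AH11}, first replaces the $x_k$ by nearby vectors with rational coordinates. These can be chosen in $Y$, since $Y$ is spanned by basis vectors. After that, $T$ is evaluated only on linear combinations of the $x_k$, so the proof applies unchanged. The same observation underlies \cite[Theorem 1.2]{KL17}.

Let $T:Y\to\fX$ be bounded. By (A2), every RIS $(x_k)$ in $Y$ that is bounded away from $0$ has a subsequence on which $Tx_k-\lambda x_k\to0$ for some $\lambda$. Let $(y_k)$ be another such sequence, with scalar $\lambda'$. After passing to subsequences, $x_1,y_1,x_2,y_2,\dots$ is a block sequence and $(x_k+y_k)$ is a RIS. Then (A2) forces $\lambda=\lambda'$. Hence there is one $\lambda$ such that $Sx=Tx-\lambda x$ tends to $0$ on every RIS in $Y$.

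Now let $x_k=i_{n_k}u_k$ be any bounded block sequence in $Y$, with $n_k=\max\ran x_k$. Split $x_k=y_k^N+z_k^N$, where $y_k^N$ is the image under $i_{n_k}$ of the part of $u_k$ carried by the weights at least $m_N^{-1}$. Both parts lie in $Y$ by \eqref{vanish}. By (A1), $Sy_k^N\to0$ as $k\to\infty$ for each $N$. Choose $k_1<k_2<\cdots$ recursively so that $\|Sy_{k_l}^{N_l}\|<1/l$, where $N_1=1$ and $N_{l+1}=n_{k_l}$. Apart from zero terms, $(z_{k_l}^{N_l})$ is a RIS by (A1), so $Sx_{k_l}\to0$. Thus every bounded block sequence in $Y$ has a subsequence on which $S$ tends to $0$. The decomposition of $Y$ is shrinking, and so $S$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmZ}]
Let $\cC=\cB/\cR$, and write $\bar b$ for the class of $b\in\cB$. The dual $F_0=\cC^*$ is a faithful left $\cC$-module under $(c\phi)(c')=\phi(c'c)$. Let $F$ and its submodules $F_1,\dots,F_t$ be given by Lemma \ref{inv}.

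Let $W_0$ and $\pi$ be given by Theorem \ref{thmW} with $p=\infty$, and fix an isomorphic embedding $j_0:W_0\to c_0$. Choose a linear right inverse $\sigma:\cC\to\cB$ of the quotient map with $\sigma(1)=1$. Identify $c_0(F_0)$ with $\cL(\cC,c_0)$, and define an embedding $j:W_0\to c_0(F_0)\subset c_0(F)$ by
\[
(jw)(c)=j_0\pi(\sigma(c))w.
\]
Since $\sigma(c)b-\sigma(c\bar b)\in\cR$, the operator $j\pi(b)-\bar bj$ is compact for every $b\in\cB$. Put
\[
W=jW_0\oplus c_0(F_1)\oplus\dots\oplus c_0(F_t)\subset c_0(F)^{t+1},
\]
and identify $c_0(F)^{t+1}$ with $c_0(F)$ by relabelling the coordinates. Transfer $\pi(b)$ to $jW_0$, and let it act as $\bar b$ on the other summands. Compact operators from or into $c_0$ are approximable. Hence
\begin{equation}\label{W}
\cK(W)=\pi(\cR)\oplus\cA(W),\qquad\text{and}\qquad \pi(b)-\bar b|_W:W\to c_0(F)\ \text{ is compact}.
\end{equation}

Let $X=\fX\otimes F$ and $X_0=Y\otimes F$, and denote the induced surjection $X\to c_0(F)$ again by $q$. Our space is
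\[
Z=q^{-1}(W)\subset X.
\]
The map $\rho=q|_Z:Z\to W$ is onto and has kernel $X_0$. In the first two claims $U$ is an arbitrary Banach space.

\smallskip
\underline{Claim 1}. \emph{If $S:U\to Z$ is compact and $\rho S$ is approximable, then $S$ is approximable.}

Let $R:U\to W$ have finite rank and $\|\rho S-R\|<\delta$. By (b), $\rho S-R$ has a compact lifting $S'$ of norm at most $C\delta$, which necessarily takes values in $Z$. The compact operator $S-S'$ takes values in a finite-dimensional extension of $X_0$. That space has the A.P., so $S-S'$ is approximable. Let $\delta\to0$.

\smallskip
\underline{Claim 2}. \emph{Every compact $S:X_0\to U$ has an approximable extension $X\to U$ of norm at most $C\|S\|$. If $S:W\to U$ is bounded and $S\rho$ is approximable, then so is $S$.}

By (a) there is a right inverse $\tau:X_0^*\to X^*$ of the restriction map, and every compact $S:X_0\to U$ is approximable. The required extension is $S^{**}\tau^*|_X$, and it has finite rank if $S$ does. For the second assertion, let $R:Z\to U$ have finite rank and $\|S\rho-R\|<\delta$. Then $R|_{X_0}$ has a finite rank extension $R'$ to $Z$ of norm at most $C\delta$. We have $R-R'=R''\rho$ with $R''$ of finite rank, and $\|S-R''\|\le C\delta$ because $\rho$ is open.

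\smallskip
By \eqref{W} and (b) we can choose compact liftings $K_b:W\to X$ of $\pi(b)-\bar b|_W$, depending linearly on $b$. Define
\[
\widetilde\pi(b)z=\bar bz+K_b\rho z\qquad(z\in Z).
\]
Then $q\widetilde\pi(b)=\pi(b)\rho$, so $\widetilde\pi(b)\in\cL(Z)$. This operator acts as $\bar b$ on $X_0$ and induces $\pi(b)$ on $Z/X_0=W$. It is therefore invertible if $b$ is, and it is compact if and only if $b\in\cR$. The operator $\widetilde\pi(b)\widetilde\pi(b')-\widetilde\pi(bb')$ is compact and is annihilated by $\rho$, so it is approximable by Claim 1. If $\widetilde\pi(b)$ is approximable, then $b\in\cR$ and $\pi(b)\in\cA(W)$ by Claim 2, so $b=0$. Thus $b\mapsto\widetilde\pi(b)+\cA(Z)$ is an injective homomorphism. The next two claims identify its range and the image of $\cR$.

\smallskip
\underline{Claim 3}. $\cK(Z)=\widetilde\pi(\cR)+\cA(Z)$.

Let $T\in\cK(Z)$. After subtracting an approximable extension of $T|_{X_0}:X_0\to Z$, we may assume that $T=S\rho$ with $S:W\to Z$ compact. By \eqref{W} there is $r\in\cR$ such that $\rho S-\pi(r)\in\cA(W)$. Then $\rho(T-\widetilde\pi(r))=(\rho S-\pi(r))\rho$ is approximable, and Claim 1 applies.

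\smallskip
\underline{Claim 4}. $\cL(Z)=\widetilde\pi(\cB)+\cK(Z)$.

Let $T\in\cL(Z)$. By (c) there is $a\in\cL(F)$, acting on $X$ as $I_{\fX}\otimes a$, such that $(T-a)|_{X_0}:X_0\to X$ is compact. By Claim 2 we can write
\[
T-a|_Z=K+S\rho,
\]
where $K:Z\to X$ is compact and $S:W\to X$ is bounded. The operator $S$ is compact too. Otherwise, since $W$ embeds in $c_0$, there would be a sequence $(w_i)$ in $W$ equivalent to the unit vector basis of $c_0$ with $\inf_i\|Sw_i\|>0$. The Bessaga--Pe{\l}czy\'nski theorem \cite[Proposition 2.e.4]{LT77} would then give a copy of $c_0$ in $\fX$.

So $T-a|_Z$ is compact. Since $qT$ takes values in $W$ and $\rho$ is open, the map $W\to c_0(F)/W$ induced by $a$ is compact. On the summand $c_0(F_k)$ this is the coordinatewise map $c_0(F_k)\to c_0(F/F_k)$ given by $a$, which is compact only if $aF_k\subset F_k$. By Lemma \ref{inv}, $a=\bar b$ for some $b\in\cB$. Hence $T-\widetilde\pi(b)$ is compact.

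\smallskip
Finally, $W$ fails the A.P., since its complemented subspace $jW_0$ does. By \cite[Theorem 1.e.4]{LT77} some compact operator into $W$ is not approximable. By (b) it lifts to a compact operator into $Z$, which cannot be approximable either. So $Z$ fails the A.P.
\end{proof}

\begin{remark}
The Argyros--Haydon space enters only through Proposition \ref{AH}. Theorem \ref{thmW} and part (ii) of Theorem \ref{main} are independent of it. The space $Z$ is not reflexive, and we have not decided whether part (i) of Theorem \ref{main} can hold for a reflexive space. We also leave open which infinite-dimensional radical Banach algebras have the form $\cK(X)/\cA(X)$.
\end{remark}

\end{document}
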